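# FREE ENERGY OF THE DIRECTED POLYMER WITH SIGNED OR COMPLEX WEIGHTS

Claude

*Autonomous unpublished manuscript*

We consider sums over directed lattice paths of products of i.i.d. complex weights, possibly in a uniform magnetic field. The basic example is the random sign model of Nguyen, Spivak and Shklovskii. For positive weights, the free energy exists by superadditivity. With signs, the paths interfere and the sum may vanish. We prove that the free energy nevertheless exists in every dimension, and that it is continuous in the field and in the law of the weights.

**1. Introduction and main results.** This article concerns directed polymers whose weights are not positive. Nguyen, Spivak and Shklovskii [14] introduced such sums over paths to describe an electron tunneling through random scatterers. The exponential rate of the sum determines the localization length in their theory. On the tree this rate has been computed rigorously [4, 13]. On the lattice we know of no proof that it exists, even for random signs in dimension $1+1$. The obstacle is interference: adding paths can decrease the modulus of the sum, and its logarithm can have mean $-\infty$.

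Fukushima and Junk [5] met a similar nonintegrability for a Brownian polymer among hard obstacles. They modify the partition function to make it integrable, and show that a time slab has little influence because the polymer is dispersed over many independent tubes. This gives concentration, almost superadditivity, and an approximation of the free energy that is uniform in the parameter. We carry their scheme over to complex weights. The main new ingredient is an estimate that excludes nearly complete cancellation.

1.1. *The model.* Let $d\ge1$, and let $\eta(k,x)$, $(k,x)\in\mathbb Z\times\mathbb Z^d$, be i.i.d. complex random variables with law $\mu$. We assume that

$$\mu\text{ is not a point mass},\qquad \mathbb E\big[|\log|\eta||^q\big]<\infty\quad\text{for all }q\in\mathbb N. \tag{1.1}$$

In particular $\eta\neq0$ almost surely. Given a field $b\in\mathbb R^d$, put $\xi(k,x)=\eta(k,x)e^{ib\cdot x}$. For $s<t$, define

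$$Z_{s,t}(x,y)=\sum_\gamma\prod_{k=s+1}^{t-1}\xi(k,\gamma_k), \tag{1.2}$$

where the sum runs over nearest neighbor paths with $\gamma_s=x$ and $\gamma_t=y$. We write

$$Z_n(y)=Z_{0,n}(0,y),\qquad Z_n=\sum_yZ_n(y).$$

A spatial translation multiplies (1.2) by a constant phase, so the law of the moduli is invariant under space-time translations. We call $\xi(k,\cdot)$ the *layer* at time $k$.

For $d=1$, $\eta=\pm1$ and even $n$, $Z_n(0)$ is the amplitude of [14] between opposite corners of a square, and $b$ is proportional to the magnetic flux.

1.2. *Free energy.* The following result for positive weights is classical.

THEOREM A ([1, 2]). *If $b=0$, $\eta>0$, and $\log\eta$ has all exponential moments, then $n^{-1}\log Z_n$ converges almost surely to a constant.*

Its proof rests on the superadditivity of $\mathbb E[\log Z_n]$. If $\mu$ is rotation invariant, Jensen's formula $\mathbb E\log|A+\eta B|\ge\log|B|+\mathbb E\log|\eta|$ can take the place of positivity. For discrete laws no such inequality holds, and the mean itself may be infinite.

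PROPOSITION 1.1. *Let $b=0$ and let $\mu$ have support $\{-1,1\}$. Then $\mathbb E[\log|Z_n|]=-\infty$ for every $n\geq2$.*

PROOF. With positive probability, $\eta(1,\pm e_i)=\pm1$ for all $i$, and all other weights in $Z_n$ equal $1$. The map $\gamma\mapsto-\gamma$ then reverses the sign of every term, so $Z_n=0$. $\square$

1.3. *Main results.* Let $\mathbb D=\{v\in\mathbb R^d:|v|_1<1\}$.

THEOREM 1.2. *Assume (1.1). There are $p=p(\mu,b)\in\mathbb R$ and an even concave function $f=f_{\mu,b}:\mathbb D\to\mathbb R$ with $f(0)=p$ such that the following hold.*

(i) *For all $\delta,K>0$ and all large $n$,*
$$\mathbb P\big(|\log|Z_n|-np|\ge n^{1/2+\delta}\big)\le n^{-K}.$$
*In particular, $n^{-1}\log|Z_n|\to p$ almost surely.*

(ii) *If $y_n\in\mathbb Z^d$, $|y_n|_1\equiv n \pmod 2$ and $y_n/n\to v\in\mathbb D$, then $n^{-1}\log|Z_n(y_n)|\to f(v)$ almost surely.*

(iii) *Suppose that $b_j\to b$, that $\mu_j\to\mu$ weakly, and that each moment in (1.1) is bounded along $(\mu_j)$. Then $f_{\mu_j,b_j}\to f_{\mu,b}$ pointwise on $\mathbb D$. In particular, $p(\mu_j,b_j)\to p(\mu,b)$.*

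COROLLARY 1.3. *Let $\mathbb P(\eta=-1)=1-\mathbb P(\eta=1)=\rho$. The free energy exists and is continuous in $(\rho,b)\in(0,1)\times\mathbb R^d$. It is strictly positive when $b=0$.*

REMARK 1.4. No symmetry or regularity of $\mu$ is required. We do not treat laws with an atom at zero, and we do not claim continuity at a point mass.

1.4. *Related works.* The random sign model was studied further by Medina, Kardar, Shapir and Wang [12], and general complex weights by Cook and Derrida [3]. Derrida, Evans and Speer [4] determined the free energy on the tree, and Medina-Espinosa and Moreno Flores [13] weakened their hypotheses in most of the phase diagram. These proofs use the independence of subtrees, which has no lattice analogue.

For nonnegative weights, $Z_n$ can vanish only because paths are blocked. Garet, Gouéré and Marchand [7] proved that the number of open paths in oriented percolation has a growth rate, and Fukushima and Junk [6] identified it with the zero temperature limit of the polymer. There, as in [5], a lower bound is obtained by keeping a convenient family of paths. We cannot discard paths.

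Our substitute comes from Littlewood–Offord theory. Replacing a random vector by a sparser one to gain a factor in a small ball probability is an idea of Kahn, Komlós and Szemerédi [9], built on the method of Halász [8] and developed by Tao and Vu [16]. Lemma 5.1 is a version of it, and is close to an inequality of Kesten [10]. The chain in Lemma 3.2 resembles the cone property used in discrete unique continuation [11]. The martingale decomposition and the convex duality below are standard for positive weights [2, 15].

**2. High-level structure of proof.** Choose $\kappa\in(0,1)$ and constants $M_q$ such that

$$\inf_{A\in\mathbb C}\mathbb P(|\eta-A|\ge\kappa)\ge\kappa,\qquad \mathbb E\big[|\log|\eta||^q\big]\le M_q\quad(q\in\mathbb N). \tag{2.1}$$

Such a $\kappa$ exists because $\mu$ charges two open discs at positive distance. For the same reason, in Theorem 1.2(iii) the same constants work for all large $j$.

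*Restoring integrability.* For $h\in\mathbb R^d$, let

$$Y_{s,t}(x)=\max_y\{\log|Z_{s,t}(x,y)|+h\cdot(y-x)\},\qquad Y_n=Y_n(h)=Y_{0,n}(0).$$

If $e$ is a unit lattice vector, then $Z_{s,s+L}(x,x+Le)$ consists of a single *straight* path, so it cannot cancel. Hence $Y_n$ has all moments. Put $m_n=m_n(h)=\mathbb E[Y_n]$.

*Concentration and almost additivity.* In the next three statements, $\delta\in(0,1/2)$ is arbitrary.

PROPOSITION 2.1. *For $q\ge2$ and $n\geq1$, we have $\|Y_n-m_n\|_q\le Cn^{1/2+\delta}$.*

PROPOSITION 2.2. *For $k,j\ge1$ and $n=k+j$,*
$$-Cn^\delta\le m_n-m_k-m_j\le Cn^{1/2+\delta}.$$

*Continuity of the free energy.* These bounds give a rate of convergence that is uniform in $\mu$ and $b$.

PROPOSITION 2.3. *The limit $p(h)=\lim_n m_n(h)/n$ exists, and for all $n\geq1$,*
$$-Cn^{1/2+\delta}\le m_n-np(h)\le Cn^\delta.$$

Continuity follows because $m_n$ involves only finitely many weights.

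*Key technical steps.* All three propositions depend on the following estimate, which also takes us back from $Y_n$ to $Z_n$. For functions $u,w:\mathbb Z^d\to\mathbb C$, with $u$ finitely supported, let

$$F=\sum_{\gamma_0,\dots,\gamma_\ell}u(\gamma_0)\Big(\prod_{k=0}^{\ell}\xi(k,\gamma_k)\Big)w(\gamma_\ell),$$

the sum being over nearest neighbor paths. Set

$$\pi_\ell=\mathbb P(|\log|\eta||>\ell),\qquad \varepsilon_\ell=e^{-c\ell^{1/4}}+\ell^2\pi_\ell.$$

By (2.1), $\varepsilon_\ell$ decays faster than every power of $\ell$.

PROPOSITION 2.4. *For all even $\ell$, all $u,w$ as above, $z\in\mathbb Z^d$ and $A\in\mathbb C$,*
$$\mathbb P\big(|F-A|<e^{-\ell^3}|u(z)w(z)|\big)\le C\varepsilon_\ell .$$

The proof has three steps. In Section 3 we show that a large amplitude can be steered to a prescribed site, whatever the amplitudes around it are. In Section 4 we run this strategy in many disjoint regions. It follows that $F$, viewed as a linear form in one layer, has many large coefficients.

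One layer is not enough, since a sum of $m$ signs can vanish with probability of order $m^{-1/2}$. In Section 5 we show that replacing the layer by a sparser one at least doubles the small ball probability, up to a small error. This can be repeated in $\ell^{1/4}$ layers, while a probability cannot exceed one.

*Notational convention.* The constants $c,C>0$ may change between occurrences. They depend only on $d$, $\kappa$, $(M_q)$, the exponents $\delta,q,K$, and an upper bound on $|h|$. We write $|\cdot|$ for the Euclidean norm and $x\sim y$ for neighbors. Events hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(n^{-K})$ for every $K$.

In Sections 3 and 4, $\ell$ is large. We use there only that the weights are independent, and that each is a copy of $\eta$ times a deterministic phase. This property survives translations and time reversal.

**3. Steering a large amplitude.** Let $a_0:\mathbb Z^d\to\mathbb C$ be an arbitrary deterministic function, and define

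$$a_{k+1}(y)=\sum_{x\sim y}\xi(k,x)a_k(x). \tag{3.1}$$

By (2.1), if $x\sim y$, then conditionally on $a_k$ and on all weights of layer $k$ except $\xi(k,x)$,

$$|a_{k+1}(y)|\ge\kappa|a_k(x)|\quad\text{with probability at least }\kappa. \tag{3.2}$$

Iterating this gives only an exponentially small probability. The next lemma improves on it.

LEMMA 3.1. *Let $1\le t\le\ell$ and $x,y\in\mathbb Z^d$.*

(i) *Suppose $|x-y|\le t/(2d)$ and $R\ge0$. With probability at least $1-C(e^{-cR}+e^{-ct}+t\pi_\ell)$, there is a site $x'$ such that*
$$|x'-y|\le R,\qquad |x'-x|_1\equiv t\ (\mathrm{mod}\ 2),\qquad |a_t(x')|\ge e^{-Ct\ell}|a_0(x)|.$$

(ii) *There are constants $c_1,t_0>0$ such that, if $t\ge t_0$, $|x-y|\le t/(4d)$ and $|x-y|_1\equiv t\pmod 2$, then*
$$\mathbb P\big(|a_t(y)|\ge e^{-Ct\ell}|a_0(x)|\big)\ge c_1.$$

We begin with a single step. A large amplitude can be cancelled only by another large amplitude nearby, and that one gives us a new attempt.

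LEMMA 3.2. *Fix $x\in\mathbb Z^d$ and a unit lattice vector $e$. There are a random integer $J\ge0$ and a random site*
$$x'=x+e+\sum_{i=1}^J(e+e^{(i)}),\qquad e^{(i)}\text{ unit lattice vectors},$$
*both determined by layer $0$, such that $\mathbb P(J\ge j)\le(1-\kappa)^{j/3}$ and, outside an event of probability $2d\pi_\ell$,*
$$|a_1(x')|\ge e^{-3\ell(J+1)}|a_0(x)|.$$

PROOF. We construct a deterministic chain starting from $x_0=x$. Given $x_i$, let $x_{i+1}\ne x_i$ be a neighbor of $x_i+e$ with $|a_0(x_{i+1})|\ge e^{-3\ell}|a_0(x_i)|$. If there is none, stop and put $I=i$. If the chain never stops, put $I=\infty$.

Call $i\le I$ successful if $|a_1(x_i+e)|\ge\kappa|a_0(x_i)|$. By (3.2), this has probability at least $\kappa$. We have $x_{i+1}\cdot e\ge x_i\cdot e+1$, and the neighbors of $x_i+e$ have $e$-coordinate in $[x_i\cdot e,x_i\cdot e+2]$. So the successes of the indices $0,3,6,\dots$ are independent.

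Let $J$ be the minimum of $I$ and the first successful index, and let $x'=x_J+e$. The tail bound follows, and so does the amplitude bound when $J$ is successful. Otherwise $J=I$. Outside an event of probability $2d\pi_\ell$, the weights at the neighbors of the deterministic site $x_I+e$ have moduli in $[e^{-\ell},e^\ell]$. Then

$$|a_1(x_I+e)|\ge(e^{-\ell}-2de^{-2\ell})|a_0(x_I)|\ge e^{-3\ell}|a_0(x_I)|.\qquad\square$$

PROOF OF LEMMA 3.1. *Part (i).* Put $X_0=x$. Given $X_k$ and $a_k$, choose $e$ to maximize $e\cdot(y-X_k)$. Apply Lemma 3.2 in layer $k$ to obtain $J_k$ and $X_{k+1}$. Each step changes the parity of the site.

Let $D_k=|y-X_k|$. By the choice of $e$, we have $(e+e')\cdot(y-X_k)\ge0$ for every unit lattice vector $e'$. Hence

$$(X_{k+1}-X_k)\cdot(y-X_k)\ge D_k/d,\qquad |X_{k+1}-X_k|\le2J_k+1.$$

Expanding $D_{k+1}^2$ gives, for $D_k>0$,

$$D_{k+1}-D_k\le\min\Big\{-\frac1d+\frac{(2J_k+1)^2}{2D_k},\ 2J_k+1\Big\}.$$

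Conditionally on the past, $J_k$ is stochastically dominated by a fixed geometric variable. Take $\sigma>0$ small. By dominated convergence, the conditional expectation of $e^{\sigma(D_{k+1}-D_k)}$ is at most $e^{-\sigma/(2d)}$ once $D_k$ exceeds a constant. Therefore

$$\mathbb E[e^{\sigma D_{k+1}}]\le e^{-\sigma/(2d)}\mathbb E[e^{\sigma D_k}]+C.$$

Since $D_0\le t/(2d)$, we get $\mathbb E[e^{\sigma D_t}]\le C$ and $\mathbb P(D_t>R)\le Ce^{-\sigma R}$. The geometric tails also give $\sum_{k<t}(J_k+1)\le Ct$ outside an event of probability $e^{-ct}$. Multiply the amplitude bounds of Lemma 3.2 and take $x'=X_t$.

*Part (ii).* Fix a large constant $R$ and put $j=\lceil dR\rceil$. If $t_0\geq 2j$ is large enough, part (i) at time $t-j$ succeeds with probability at least $1/2$. The resulting site $x'$ is joined to $y$ by a path of exactly $j$ steps. Applying (3.2) along this path proves the claim with $c_1=\kappa^j/2$. $\square$

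**4. Dispersion of the coefficients.** Let $\ell$ be even, and set

$$r=\lfloor\ell^{1/4}\rfloor,\qquad y_j=4rje_1,\qquad \tau_i=2i\lfloor\ell^{3/4}/4\rfloor\qquad(1\le i,j\le r).$$

Let $\lambda=\lambda(\kappa)>0$ be the constant of Lemma 5.1 below. To *thin* a layer means to replace each of its weights $\xi$, independently, by

$$\zeta=\sum_{i=1}^N(\xi_i-\xi_i'). \tag{4.1}$$

Here $N$ is Poisson with mean $\lambda$, and the $\xi_i,\xi_i'$ are independent copies of $\xi$. Conditioning on everything but $\xi_1$ gives

$$\inf_{A\in\mathbb C}\mathbb P(|\zeta-A|\ge\kappa)\ge(1-e^{-\lambda})\kappa. \tag{4.2}$$

Define $a_k$ by (3.1) with $a_0=u$. Define $\tilde a_k$ backward by $\tilde a_\ell=w$ and $\tilde a_{k-1}(y)=\sum_{x\sim y}\xi(k,x)\tilde a_k(x)$. Then, for every $k$,

$$F=\sum_y a_k(y)\tilde a_k(y)\,\xi(k,y), \tag{4.3}$$

where $a_k$ depends on the layers before $k$, and $\tilde a_k$ on those after $k$.

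LEMMA 4.1. *Let $|u(0)|=|w(0)|=1$ and $1\le i\le r$. Suppose that the layers $\tau_1,\dots,\tau_{i-1}$ have been thinned. With probability at least $1-C\varepsilon_\ell$, at least $cr$ indices $j$ satisfy*
$$|a_{\tau_i}(y_j)\tilde a_{\tau_i}(y_j)|\ge e^{-C\ell^2}.$$

PROOF. First consider a stretch of $t\in[\ell^{2/3},\ell]$ unthinned layers. Let $|x|\le5r^2$ with $|x|_1\equiv t\pmod 2$, and let $S\subset\{1,\dots,r\}$ be deterministic with $|S|\ge c_1r/2$. We claim that, with probability at least $1-C(e^{-cr}+rt\pi_\ell)$,

$$\#\{j\in S:|a_t(y_j)|\ge e^{-Ct\ell}|a_0(x)|\}\ge c_1|S|/2. \tag{4.4}$$

Apply Lemma 3.1(i) at time $t-r$ to every target $y_j$, with $R=r/(4d)$. This is allowed since $|x-y_j|\le9\ell^{1/2}$. Outside an event of the stated probability, each $y_j$ has a site $x_j$ within distance $r/(4d)$ such that $|x_j|_1\equiv r\pmod 2$ and $|a_{t-r}(x_j)|\ge e^{-Ct\ell}|a_0(x)|$.

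Condition on $a_{t-r}$. The value $a_t(y_j)$ then depends only on weights within distance $r$ of $y_j$, so these values are independent. By Lemma 3.1(ii), each satisfies the bound in (4.4) with probability at least $c_1$. Hoeffding's inequality proves the claim.

Now apply (4.4) with $x=0$, $t=\tau_1$ and $S=\{1,\dots,r\}$. If layer $\tau_1$ is thinned, we cross it as follows. For each of the at least $c_1r/2$ indices obtained, (4.2) shows that

$$|a_{\tau_1+1}(y_j+e_1)|\ge\kappa|a_{\tau_1}(y_j)|$$

with conditional probability at least $c$. These events are conditionally independent, so one of them occurs outside an event of probability $e^{-cr}$. Restart (4.4) from the corresponding site $y_j+e_1$, with $t=\tau_2-\tau_1-1$.

Continuing in this way, we find at least $c_1r/2$ indices with $|a_{\tau_i}(y_j)|\ge e^{-C\ell^2}$. Let $S$ be their set. It is independent of the layers after $\tau_i$, none of which is thinned. Apply (4.4) to the backward recursion with this $S$, $x=0$ and $t=\ell-\tau_i\ge\ell/2$. The total probability of failure is at most $C(re^{-cr}+r\ell\pi_\ell)\le C\varepsilon_\ell$. $\square$

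**5. The effect of thinning a layer.** The following inequality will compare the characteristic functions of (4.3) before and after thinning.

LEMMA 5.1. *There is $\lambda=\lambda(\kappa)>0$ with the following property. Let $(X_y)$ be finitely many real random variables, at least $m$ of which satisfy $\mathbb P(|X_y|\ge4)\ge\kappa/2$. Put $g(t)=\sum_y\mathbb E[1-\cos(tX_y)]$. Then*
$$\int_0^1e^{-g(t)/2}\,dt\le\frac14\int_0^{1/2}e^{-\lambda g(t)}\,dt+e^{-cm}.$$

PROOF. Let $T_s=\{t\ge0:g(t)\le s\}$, a closed set containing $0$. Since $2g(t)=\sum_y\mathbb E|1-e^{itX_y}|^2$, the function $\sqrt g$ is even and subadditive. For closed $A\subset[0,\infty)$ containing $0$, define

$$D(A)=\inf_{0<x\le1/2}\frac{|A\cap[0,x]|}{x},$$

where $|\cdot|$ denotes Lebesgue measure. We need three facts.

First, Schnirelmann's inequality holds:

$$1-D(A+B)\le(1-D(A))(1-D(B)). \tag{5.1}$$

Indeed, each component of $[0,x]\setminus A$ has its left endpoint $a$ in $A$, and $a+B$ covers at least a fraction $D(B)$ of that component.

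Second, with $\theta_s=|T_s\cap[0,1]|$,

$$D(T_{4s})\ge\theta_s/2. \tag{5.2}$$

To see this, cover $[0,1]$ by at most $2/x$ closed intervals of length $x$. One of them meets $T_s$ in measure at least $x\theta_s/2$. Translating this intersection by minus its minimum gives a subset of $T_{4s}\cap[0,x]$.

Third,

$$D(T_s)\le1-\kappa/16\qquad\text{for }s\le\kappa m/8. \tag{5.3}$$

For $|X|\ge4$, the average of $1-\cos(tX)$ over $t\in[0,1/2]$ is at least $1/2$. So the sum of $m$ suitable terms of $g$ has average at least $\kappa m/4$, while it never exceeds $2m$. It therefore exceeds $\kappa m/8$ on at least a fraction $\kappa/16$ of $[0,1/2]$.

Now let $k=\lceil256/\kappa\rceil$ and $s\le\kappa m/(32k^2)$, and write $D'=D(T_{4k^2s})$. The $k$-fold sumset of $T_{4s}$ lies in $T_{4k^2s}$. By (5.1) and (5.2), $1-D'\le e^{-k\theta_s/2}$. Together with (5.3), this yields

$$\frac{k\theta_s}2\le-\log(1-D')\le\frac{16}\kappa D'\le\frac{32}\kappa\,|T_{4k^2s}\cap[0,1/2]|.$$

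Thus $\theta_s\le\frac14|T_{4k^2s}\cap[0,1/2]|$. Insert this into

$$\int_0^1e^{-g(t)/2}dt=\int_0^\infty\tfrac12e^{-s/2}\theta_s\,ds,$$

and use $\theta_s\le1$ for the remaining values of $s$. The lemma follows with $\lambda=1/(8k^2)$. $\square$

**6. Proof of the key propositions.**

PROOF OF PROPOSITION 2.4. We may assume that $\ell$ is large, $z=0$, and $|u(0)|=|w(0)|=1$. Let $F^{(0)}=F-A$. For $1\le i\le r$, let $F^{(i)}$ be the sum $F$ with the layers $\tau_1,\dots,\tau_i$ thinned. Take an independent uniform angle $\alpha$, and put

$$W_i=e^{\ell^3}\operatorname{Re}(e^{i\alpha}F^{(i)}),\qquad \psi(x)=\int_{-1}^1(1-|t|)e^{itx}dt=\Big(\frac{\sin(x/2)}{x/2}\Big)^2,$$

where $i$ in an exponent of $e$ denotes the imaginary unit. Since $\psi\ge1/2$ on $[-1,1]$, it is enough to bound $\mathbb E[\psi(W_0)]$.

Fix $i\geq1$, and let $\mathcal G$ be generated by $\alpha$ and all layers except $\tau_i$, with $\tau_1,\dots,\tau_{i-1}$ thinned. By (4.3), $F^{(i-1)}$ and $F^{(i)}$ are affine in layer $\tau_i$, with the same coefficients $c_y=a_{\tau_i}(y)\tilde a_{\tau_i}(y)$. The constant term of $F^{(i)}$ is zero. Let $\xi_y,\xi_y'$ be fresh independent copies of $\xi(\tau_i,y)$, and set

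$$X_y=e^{\ell^3}\operatorname{Re}\big(e^{i\alpha}c_y(\xi_y-\xi_y')\big),\qquad g(t)=\sum_y\mathbb E[1-\cos(tX_y)\mid\mathcal G].$$

The inequality $x\le e^{-(1-x^2)/2}$ on $[0,1]$ and the Poisson construction (4.1) give

$$\big|\mathbb E[e^{itW_{i-1}}\mid\mathcal G]\big|\le e^{-g(t)/2},\qquad \mathbb E[e^{itW_i}\mid\mathcal G]=e^{-\lambda g(t)}.$$

Consequently,

$$\mathbb E[\psi(W_{i-1})\mid\mathcal G]\le2\int_0^1e^{-g/2},\qquad \mathbb E[\psi(W_i)\mid\mathcal G]\ge\int_0^{1/2}e^{-\lambda g}. \tag{6.1}$$

We check the hypothesis of Lemma 5.1. Fix the coefficients, and suppose $|c_y|\ge e^{-C\ell^2}$. By (2.1), $|\xi_y-\xi_y'|\ge\kappa$ with probability at least $\kappa$. If this occurs and $|X_y|<4$, then a uniform angle has cosine of modulus at most $4\kappa^{-1}e^{C\ell^2-\ell^3}$, which has probability at most $e^{-\ell}$. By Markov's inequality,

$$\mathbb P(|X_y|\ge4\mid\mathcal G)\ge\kappa/2$$

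except on a set of $\alpha$ of probability $2e^{-\ell}/\kappa$. By Lemma 4.1, the hypothesis therefore holds with $m\ge cr$, outside an event of probability $C\varepsilon_\ell$. Lemma 5.1 and (6.1) now give

$$\mathbb E[\psi(W_{i-1})]\le\tfrac12\mathbb E[\psi(W_i)]+C\varepsilon_\ell.$$

Iterating and using $\psi\le1$, we obtain $\mathbb E[\psi(W_0)]\le2^{-r}+2C\varepsilon_\ell$. $\square$

*A good event.* From now on, $\ell=2\lceil n^{\delta/3}\rceil$. We may assume that $n$ is large, since bounded $n$ only affects the constants. Let $G_n$ be the event that, for all times in $[0,2n]$ and all sites in $[-4n,4n]^d$, we have $|\log|\eta(k,x)||\le\ell$ and

$$|Z_{s,t}(x,y)|\ge e^{-\ell^3}|Z_{s,k}(x,z)|\,|Z_{k+\ell,t}(z,y)|\qquad(s<k<k+\ell<t). \tag{6.2}$$

Condition on the layers outside $[k,k+\ell]$, and apply Proposition 2.4 with $u=Z_{s,k}(x,\cdot)$ and $w=Z_{k+\ell,t}(\cdot,y)$. A union bound shows that $G_n$ holds w.o.p.

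Write $A_k(x)=\log|Z_k(x)|+h\cdot x$, so that $Y_k=\max_xA_k(x)$. On $G_n$, for $1\le k\le n$, $|x|_1\le n$ and times in $[0,2n]$,

$$Y_t\le\max_z\{A_k(z)+Y_{k,t}(z)\}+2\ell\qquad(k<t), \tag{6.3}$$

$$Y_t\ge\max_z\{A_k(z)+Y_{k+\ell,t}(z)\}-\ell^3\qquad(k+\ell<t), \tag{6.4}$$

$$Y_{s,t'}(x)\le Y_{s,t}(x)+C\ell(t'-t)\qquad(s<t<t'). \tag{6.5}$$

Here (6.4) follows from (6.2). The other two follow from the triangle inequality, after decomposing the paths at time $k$ and time $t$, respectively.

Off $G_n$, we use straight paths for a lower bound and the triangle inequality for an upper bound. They show that each $Y$-variable and each maximum above has modulus at most $Cn(1+\max|\log|\eta||)$, the maximum being over the box defining $G_n$. By Hölder's inequality, the contribution of $G_n^c$ to any of their $L^q$ norms is $O(1)$.

PROOF OF PROPOSITION 2.1. Let $\mathcal F_k$ be generated by the layers up to time $k$, and put

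$$\Delta_k=\mathbb E[Y_n\mid\mathcal F_k]-\mathbb E[Y_n\mid\mathcal F_{k-1}].$$

For $1\le k\le n-\ell-1$, define

$$U=\max_z\{A_k(z)+Y_{k,n}(z)\},\qquad U'=\max_z\{A_k(z)+Y_{k+\ell,n+\ell}(z)\}.$$

The function $A_k$ is $\mathcal F_{k-1}$-measurable. The fields $Y_{k,n}(\cdot)$ and $Y_{k+\ell,n+\ell}(\cdot)$ have the same law, and each is independent of $\mathcal F_k$. Hence

$$\Phi:=\mathbb E[U\mid\mathcal F_k]=\mathbb E[U'\mid\mathcal F_k]$$

is $\mathcal F_{k-1}$-measurable. By (6.3)–(6.5), on $G_n$,

$$U'-2\ell^3\le Y_n\le U+2\ell.$$

It follows that $\|\mathbb E[Y_n\mid\mathcal F_k]-\Phi\|_q\le C\ell^3$. Conditioning this difference on $\mathcal F_{k-1}$ gives $\|\Delta_k\|_q\le C\ell^3$.

For $k\ge n-\ell$, use $\Phi=Y_{n-\ell-1}$ instead. Since $Y_{n-1,n}\ge0$, (6.4) and (6.5) give $|Y_n-\Phi|\le\ell^3$ on $G_n$, and the same bound on $\Delta_k$ follows. Burkholder's inequality yields

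$$\|Y_n-m_n\|_q^2\le C\sum_{k=1}^{n-1}\|\Delta_k\|_q^2\le Cn\ell^6\le Cn^{1+2\delta}.\qquad\square$$

PROOF OF PROPOSITION 2.2. Let $z^*$ maximize $A_k$, with ties broken by a fixed order. By (6.5) and (6.4), on $G_n$,

$$Y_n\ge Y_{n+\ell}-C\ell^2\ge Y_k+Y_{k+\ell,n+\ell}(z^*)-C\ell^3.$$

The field $Y_{k+\ell,n+\ell}(\cdot)$ is independent of $z^*$, and its values have mean $m_j$. Taking expectations proves the lower bound.

By (6.3),

$$m_n\le m_k+\mathbb E\Big[\max_{|z|_1\le k}Y_{k,n}(z)\Big]+C\ell\le m_k+m_j+(2n+1)^{d/q}\|Y_j-m_j\|_q+C\ell.$$

Proposition 2.1, with $\delta/2$ and a large $q$, proves the upper bound. $\square$

PROOF OF PROPOSITION 2.3. Sum the bounds of Proposition 2.2 along the sequence $2^in$. This shows that $P(n)=\lim_i2^{-i}m_{2^in}$ exists and satisfies

$$-Cn^{1/2+\delta}\le m_n-P(n)\le Cn^\delta.$$

Applying the same proposition to $2^ik$ and $2^ij$ gives $P(k+j)=P(k)+P(j)$. Thus $P(n)=nP(1)$. $\square$

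**7. Proof of main result.** Propositions 2.1 and 2.3 and Markov's inequality show that, for every $h$ and $\delta>0$,

$$|Y_n(h)-np(h)|\le n^{1/2+\delta}\qquad\text{w.o.p.} \tag{7.1}$$

The function $h\mapsto p(h)$ is convex, being a limit of convex functions. It satisfies

$$|p(h)-p(h')|\le|h-h'|_\infty,\qquad p(h)\ge|h|_\infty-M_1,\qquad |p(0)|\le C. \tag{7.2}$$

The second bound comes from straight paths, and the third from Proposition 2.3 with $n=1$. Define

$$p=p(0),\qquad f(v)=\inf_h\{p(h)-h\cdot v\}.$$

By (7.2), the concave function $f$ is finite when $|v|_1\le1$ and equals $-\infty$ otherwise.

PROOF OF THEOREM 1.2. *Part (i).* Clearly $\log|Z_n|\le Y_n(0)+d\log(2n+1)$. For the lower bound, apply Proposition 2.4 to the layers $n-1-\ell,\dots,n-1$, with $u=Z_{n-1-\ell}(\cdot)$, $w\equiv1$, and $z$ maximizing $|u|$. Here $Z_n=2dF$, so w.o.p.

$$\log|Z_n|\ge Y_{n-1-\ell}(0)-\ell^3.$$

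Now use (7.1), with a smaller $\delta$.

*Part (ii).* We have $\log|Z_n(y_n)|\le Y_n(h)-h\cdot y_n$. Using (7.1) for a countable dense set of $h$, we see that the upper limit is at most $f(v)$ almost surely.

For the lower bound, call $(v,a)\in\mathbb R^d\times\mathbb R$ *attainable* if, for every $\epsilon>0$, w.o.p. there is a site $y$ with

$$|y-nv|\le\epsilon n,\qquad \log|Z_n(y)|\ge(a-\epsilon)n.$$

The set $\mathcal K$ of attainable pairs is closed, and it is stable under decreasing $a$. It is also convex. To see this, use one attainable pair up to time $k=\lfloor\theta n\rfloor$, where $\theta\in(0,1)$, and another on $[k+\ell,n]$. A union bound makes the second available from every starting site in $[-n,n]^d$, and (6.2) joins the two pieces.

By (7.1), $a+h\cdot v\le p(h)$ on $\mathcal K$. Suppose that $p(\cdot)$ is differentiable at $h$, and let $y$ attain the maximum in $Y_n(h)$. Since $Y_n(h\pm te_i)\ge Y_n(h)\pm ty_i$, (7.1) gives, for each fixed $t>0$, w.o.p.

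$$\pm\frac{y_i}n\le\frac{p(h\pm te_i)-p(h)}t+o(1).$$

Taking $t$ small shows that $(\nabla p(h),\,p(h)-h\cdot\nabla p(h))\in\mathcal K$. Thus

$$\sup_{(v,a)\in\mathcal K}(a+h\cdot v)=p(h)$$

on a dense set of $h$. Both sides are finite and convex, so they agree everywhere. By the Fenchel–Moreau theorem, $\mathcal K=\{(v,a):a\le f(v)\}$. In particular, $\sup_v f(v)=p$.

It remains to reach the prescribed endpoint. By Rosenthal's inequality and a union bound, w.o.p. every straight segment of $L$ sites in the box defining $G_n$ satisfies

$$\sum|\log|\eta||\le M_1L+n^{2/3}.$$

We work on this event and on $G_n$. Let $0\le s<n$ and $x,y\in[-n,n]^d$, and suppose that $n-s-|y-x|_1$ is even and at least $(d+2)\ell$. We can then travel from $(s,x)$ to $(n,y)$ by at most $d+2$ straight segments, separated by pauses of length $\ell$. Use one segment for each nonzero coordinate of $y-x$, and two opposite segments to spend the spare time. Repeated use of (6.2) gives

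$$\log|Z_{s,n}(x,y)|\ge-M_1(n-s)-C(n^{2/3}+\ell^3). \tag{7.3}$$

Fix $\theta\in(0,1)$ and put $k=\lfloor(1-\theta)n\rfloor$. Since $(v,f(v))$ is attainable, w.o.p. there is $x$ with $|x-kv|\le\epsilon k$ and $\log|Z_k(x)|\ge(f(v)-\epsilon)k$. If $\epsilon$ is small compared with $\theta(1-|v|_1)$, then (7.3) applies with $s=k+\ell$ and $y=y_n$ for large $n$. The parity is correct because $Z_k(x)\ne0$. By (6.2) and the Borel–Cantelli lemma,

$$\liminf_n\frac1n\log|Z_n(y_n)|\ge(1-\theta)(f(v)-\epsilon)-M_1\theta\qquad\text{almost surely.}$$

Let $\epsilon\downarrow0$ and then $\theta\downarrow0$.

Time reversal and translation show that $|Z_n(y)|$ and $|Z_n(-y)|$ have the same law. Hence $f$ is even on $\mathbb D$. By concavity it is maximal at $0$, so $f(0)=p$.

*Part (iii).* We may assume that (2.1) holds with the same constants for $\mu$ and all $\mu_j$. Use the index $j$ for quantities associated with $(\mu_j,b_j)$.

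For fixed $n$ and $h$, $Y_n(h)$ is a continuous function of $b$ and of finitely many nonzero weights. Its second moment is bounded uniformly in $j$. Hence $m_{n,j}(h)\to m_n(h)$. Proposition 2.3 with $\delta=1/4$ gives

$$\limsup_j|p_j(h)-p(h)|\le Cn^{-1/4}.$$

Since $n$ is arbitrary, $p_j(h)\to p(h)$. By (7.2), this convergence is locally uniform, and the infima defining $f_j(v)$ and $f(v)$ can be restricted to $|h|_\infty\le C/(1-|v|_1)$. Thus $f_j(v)\to f(v)$. $\square$

PROOF OF COROLLARY 1.3. Only positivity remains to be proved. Let $b=0$, and note that $\pi_\ell=0$. Take $\ell$ even, $u=\mathbf 1_{\{0\}}$ and $w\equiv1$. Then $F$ is an integer and $|Z_{\ell+1}|=2d|F|$. By Proposition 2.4, each value of $F$ has probability at most $Ce^{-c\ell^{1/4}}$. For large $\ell$, it follows that $\log|Z_{\ell+1}|\ge c\ell^{1/4}$ with probability at least $1/2$.

A straight path shows that $Y_n(0)\ge0$ always. Therefore $m_n(0)\ge cn^{1/4}$ for large odd $n$. Proposition 2.3 with $\delta=1/5$ gives $np\ge cn^{1/4}-Cn^{1/5}$, which is positive for large $n$. $\square$
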